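# Optimal dimension bounds for the solution sets of nonlinear elliptic equations with rough coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of linear elliptic equations have few degrees of freedom, even if the coefficients are only measurable. In dimension $d$, the entire solutions of growth order $k$ form a space of dimension $O(k^{d-1})$, and local solutions can be approximated at a nearly exponential rate. The proofs count linearly independent solutions. They do not apply to nonlinear equations, whose solutions of a fixed growth order may span an infinite-dimensional space.

In this paper, both results are extended to nonlinear problems. We treat strongly monotone systems and variational inequalities on manifolds with nonnegative Ricci curvature, and fully nonlinear uniformly elliptic equations in $\mathbb R^d$. No convexity, periodicity, or continuity of the coefficients is assumed. The entire solutions of growth order $k$ are separated by $O(k^{d-1})$ linear functionals. A bounded local solution is determined in the interior by $n$ linear measurements, Hölder stably and up to an error $C\exp(-cn^{1/(d-1)})$.

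Both exponents are optimal. As an application, the global solutions of obstacle problems with rough nonlinear operators form a finite-dimensional family.

## 1. Introduction

Finite dimensionality is a basic feature of linear elliptic equations. Yau conjectured that the harmonic functions of a fixed polynomial growth order $k$ on a manifold with nonnegative Ricci curvature form a finite-dimensional space. Colding and Minicozzi proved this [12], and the optimal order $k^{d-1}$ was obtained in [13, 20]; see [21] for measurable coefficients. The local counterpart is the nearly exponential approximability of solutions in the interior of their domain, on which hierarchical matrices [6] and multiscale spectral methods [5, 28] rest. Its rates were improved in [23] and, most recently, in [18].

For nonlinear equations much less is known. The Liouville theorem for periodic coefficients [4] has a nonlinear version for solutions of linear growth [26]. In random media, higher-order Liouville theorems are available for the linearized equations [1]. The global solutions of the obstacle problem for the Laplacian were classified in [16], and the fully nonlinear case is under active study [9, 30]. Each of these results uses special structure of the operator. In numerical analysis, compression of local solution sets is used successfully for nonlinear problems [10, 29]. In [10], their low dimension is supported by homogenization and a study of tangent spaces, and a rigorous choice of the effective dimension is left open.

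In this paper, we show that neither linearity nor any special structure of the coefficients is needed. For the two classes of uniformly elliptic problems in Section 2, we prove the following.

- A bounded set of solutions on a ball has metric entropy $O(\log^d(1/\varepsilon))$ on the ball of half the radius (Corollary 6.2).
- There are $n$ linear measurements that determine each of these solutions up to an error $C\exp(-cn^{1/(d-1)})$ (Theorem 6.3).
- The entire solutions of growth order $k$ are mapped injectively into $\mathbb R^n$ by $n\le Ck^{d-1}$ linear functionals (Theorem 6.4).

The last statement is Yau's conjecture for these nonlinear equations, with the optimal order. The constants depend only on the dimension, the number of components, and the ellipticity constants. We claim nothing new for linear equations, and degenerate equations are not covered.

Several tools come from earlier work. Combining the Caccioppoli and Poincaré inequalities and iterating over thin layers is the method of [5, 6]; see also [12]. Repeated covering by means of a finite-rank projection goes back to Mallet-Paret [24] and Mañé [25] in the theory of attractors, and Collet and Eckmann [14] used it on shrinking domains. Generic linear embeddings are due to Mañé [25] and Hunt and Kaloshin [19]. Entropy and stable encoding are related in [11]. Applied to our entropy bound, that work gives the exponent $1/d$, and we reach $1/(d-1)$ by asking for Hölder instead of Lipschitz stability.

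We introduce the equations in Section 2, recall the linear argument in Section 3, and explain in Section 4 why it has to be replaced. In Section 5 we construct a coarse space for differences of solutions, from which the bounds are derived in Section 6. Section 7 treats obstacle problems and optimality.

## 2. Problem Setting

Let $M$ be a complete, connected, noncompact Riemannian manifold of dimension $d\ge2$ with nonnegative Ricci curvature, for instance $\mathbb R^d$. We fix $o\in M$ and write $B_R=B(o,R)$. For a ball $B$, the concentric ball of $s$ times the radius is $sB$. The norm of $L^2(E)$ is denoted by $\|\cdot\|_E$.

We use two facts about $M$. They are the Bishop–Gromov inequality and Buser's inequality [7]:

$$|B(x,R)|\le (R/r)^d\,|B(x,r)|\qquad(0<r\le R),\tag{2.1}$$

$$\min_{c\in\mathbb R}\|w-c\|_{B(x,r)}\le C_d\,r\,\|\nabla w\|_{B(x,r)}.\tag{2.2}$$

Let $D\subset M$ be open and $0<\lambda\le\Lambda$. Throughout, $\mathcal S$ is the set of solutions in $D$ of one fixed problem of type (A) or (B). No boundary condition is imposed.

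**(A) Monotone systems and variational inequalities.** The unknown takes values in $\mathbb R^q$. The flux $a(x,\xi)$ is measurable in $x$, has $a(\cdot,0)\in L^2_{\rm loc}$, and satisfies

$$\langle a(x,\xi)-a(x,\xi'),\xi-\xi'\rangle\ge\lambda|\xi-\xi'|^2,\qquad |a(x,\xi)-a(x,\xi')|\le\Lambda|\xi-\xi'|.$$

The lower-order term satisfies $(b(x,s)-b(x,s'))\cdot(s-s')\ge0$.

Let $\mathcal A\subset H^1_{\rm loc}(D;\mathbb R^q)$ be a set of admissible functions. We require that $(1-\chi)u+\chi v\in\mathcal A$ whenever $u,v\in\mathcal A$ and $\chi:D\to[0,1]$ is Lipschitz with compact support. This allows for no constraint, an obstacle, or a thin obstacle. A solution is a function $u\in\mathcal A$ with $b(\cdot,u)\in L^2_{\rm loc}$ such that

$$\int_D\langle a(x,\nabla u),\nabla(\varphi-u)\rangle+b(x,u)\cdot(\varphi-u)\ \ge0\tag{2.3}$$

for all $\varphi\in\mathcal A$ for which $\varphi-u$ has compact support. Without constraints, this is the system $\operatorname{div}a(x,\nabla u)=b(x,u)$.

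**(B) Fully nonlinear equations.** Here $M=\mathbb R^d$ and $q=1$. Let $\mathcal M^+(X)=\sup\{\operatorname{tr}(AX):\lambda I\le A\le\Lambda I\}$ be Pucci's operator. We consider

$$F(D^2u,x)=b(x,u),\qquad\text{where}\quad F(X,x)-F(Y,x)\le\mathcal M^+(X-Y)$$

for all symmetric $X,Y$, and $b$ is nondecreasing in $u$. Solutions are functions in $W^{2,d}_{\rm loc}(D)$ that satisfy the equation almost everywhere. For an equation $F(D^2u)=0$, we may instead take all continuous viscosity solutions.

We only need that, for $u,v\in\mathcal S$, the continuous function $z=(u-v)^+$ satisfies

$$\mathcal M^+(D^2z)\ge0\quad\text{in } D\text{ in the viscosity sense}.\tag{2.4}$$

For strong solutions, the inequality holds almost everywhere in the open set $\{u>v\}$, and hence in the viscosity sense there by the Bony–Lions maximum principle [22]. For viscosity solutions, it holds in this set by [8, Theorem 5.3], after changing $\lambda,\Lambda$ by dimensional factors. At a zero of $z$, a test function touching from above has a local minimum, so (2.4) holds there too.

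**Growth and dimension.** If $D=M$, $k\ge1$, and $t>0$, we set

$$\mathcal S_k^t=\{u\in\mathcal S:\ \|u\|_{B_R}\le t\,|B_R|^{1/2}R^k\ \text{ for all }R\ge1\},\qquad\mathcal S_k=\bigcup_{t>0}\mathcal S_k^t.$$

Thus $\mathcal S_k$ contains all solutions with $|u|\le C(1+\operatorname{dist}(\cdot,o))^k$. By (2.1), it is a subset of the Hilbert space

$$H=L^2\big(M,e^{-\operatorname{dist}(x,o)}dx;\mathbb R^q\big).$$

Let $\mathcal N(X,\varepsilon)$ be the least number of sets of diameter at most $\varepsilon$ that cover a metric space $X$. The upper box dimension of $X$ is

$$\overline{\dim}\,X=\limsup_{\varepsilon\to0}\frac{\log\mathcal N(X,\varepsilon)}{\log(1/\varepsilon)}.$$

It bounds the Hausdorff dimension and the topological dimension.

## 3. Local Approximation Spaces for Linear Equations

For a linear equation, the transfer operator restricts solutions from a ball to a smaller one [5, 28]. By the Caccioppoli and Poincaré inequalities, only boundedly many of its singular values exceed $1/2$. After the corresponding modes have been subtracted from a solution, the remainder is again a solution, and its norm on the smaller ball has been halved.

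Repeating this across $m$ thin layers gives the accuracy $2^{-m}$. The number of subtracted modes bounds the dimension of the resulting approximation space. On very large balls, the same count bounds the number of linearly independent solutions of polynomial growth.

## 4. Motivation: Difficulties in the Nonlinear Case and Main Idea

A nonlinear equation does not allow us to subtract modes, and the linear conclusion is false. The functions $\frac12(x\cdot e)_+^2$, $|e|=1$, solve $\Delta u=\mathbb 1_{\{u>0\}}$ and grow quadratically. Their Hessians jump across infinitely many different hyperplanes, so their span is infinite dimensional.

Linearization does not repair this. A difference of two solutions may solve a linear equation, but its coefficients depend on the pair. The union of the solution sets of all such equations is far too large. For example, if $|\nabla\phi|\le1/2$, then $w=x_1+\phi$ satisfies $A\nabla w=e_1$, and hence $\operatorname{div}(A\nabla w)=0$, for some uniformly elliptic $A(x)$.

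We therefore use a linear space only to gain a fixed factor, which is possible for all differences at once. Instead of subtracting coarse components, we sort the solutions into classes with nearly equal coarse components. Each class is again a set of solutions, so the step can be repeated. The coarse space is graded towards the boundary of the ball, which makes the cost of a layer of relative width $1/m$ proportional to $m^{d-1}$.

## 5. A coarse space for differences of solutions

We fix the tolerance $\theta=\frac14\,30^{-d/2}$. The equation enters Section 6 only through the following property.

**Assumption 5.1 (Local approximation of differences).** There is $N\ge1$ such that, for every ball $B$ with $2B\subset D$, some subspace $V_B\subset L^2(B;\mathbb R^q)$ of dimension at most $N$ satisfies

$$\min_{\psi\in V_B}\|u-v-\psi\|_B\le\theta\,\|u-v\|_{2B}\qquad\text{for all }u,v\in\mathcal S.$$

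### 5.1. Local spaces for monotone problems

**Proposition 5.2.** For problems of type (A), Assumption 5.1 holds with $N\le C_d\,q\,(\Lambda/\lambda)^d$.

*Proof.* Let $w=u-v$, and let $B$ have radius $r$. Choose a Lipschitz function $0\le\eta\le1$ with compact support in $2B$, with $\eta=1$ on $\frac32B$ and $|\nabla\eta|\le3/r$. We use $\varphi=u-\eta^2w$ in (2.3) for $u$, and $\varphi=v+\eta^2w$ in (2.3) for $v$. Adding the inequalities and using the monotonicity of $b$ gives

$$\int\langle a(x,\nabla u)-a(x,\nabla v),\nabla(\eta^2w)\rangle\le0.$$

Hence $\lambda\int\eta^2|\nabla w|^2\le2\Lambda\int\eta|\nabla w||\nabla\eta||w|$, and so

$$\|\nabla w\|_{\frac32B}\le\frac{6\Lambda}{\lambda r}\,\|w\|_{2B}.\tag{5.1}$$

Let $0<s\le1/2$, and let $\{y_j\}$ be a maximal $sr$-separated subset of $B$. The balls $B(y_j,sr)$ cover $B$ and lie in $\frac32B$. The balls of half this radius are disjoint. By (2.1), there are therefore at most $(5/s)^d$ points $y_j$, and each point of $M$ lies in at most $5^d$ of the balls $B(y_j,sr)$.

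Partition $B$ into measurable sets contained in these balls, one for each $j$. Let $V_B$ consist of the functions that are constant on each set. By (2.2) and (5.1),

$$\min_{\psi\in V_B}\|w-\psi\|_B\le C_d\,sr\,\|\nabla w\|_{\frac32B}\le C_d\,s\,\frac\Lambda\lambda\,\|w\|_{2B}.$$

It remains to take $s=c_d\lambda/\Lambda$. ∎

### 5.2. Local spaces for fully nonlinear problems

No energy estimate is available here, and we replace it by two estimates from [8, Theorem 4.8]. Let $Q(x,s)$ be the cube with center $x$ and side $s$. There are $C$ and $p_0\in(0,1]$, depending only on $d,\lambda,\Lambda$, with the following property. If $z\ge0$ is continuous on the closure of $Q(x,s)$ and satisfies (2.4) in $Q(x,s)$, then

$$z(x)\le Cs^{-d/2}\|z\|_{Q(x,s)},\tag{5.2}$$

$$\frac1{|Q(x,s/4)|}\int_{Q(x,s/4)}\Big(\sup_{Q(x,s)}z-z\Big)^{p_0}\le C\Big(\sup_{Q(x,s)}z-\sup_{Q(x,s/4)}z\Big)^{p_0}.\tag{5.3}$$

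The first is the local maximum principle. The second is the weak Harnack inequality for the nonnegative supersolution $\sup_{Q(x,s)}z-z$.

**Proposition 5.3.** For problems of type (B), Assumption 5.1 holds with $N=N(d,\lambda,\Lambda)$.

*Proof.* Property (2.4) is invariant under translation, dilation, and multiplication by positive constants. We may thus assume that $B=B_1$ and $\|u-v\|_{B_2}=1$. Let $z=(u-v)^+$. By (5.2), $0\le z\le C$ on $B_{3/2}$.

Set $s_j=4^{-j}/(2\sqrt d)$ and $z_j(x)=\sup_{Q(x,s_j)}z$ for $x\in B_{5/4}$. These cubes lie in $B_{3/2}$, so $C\ge z_0\ge z_1\ge\dots\ge0$. Given $J\ge1$, telescoping yields an index $0\le j<J$ with

$$\int_{B_{5/4}}(z_j-z_{j+1})\le C/J.$$

Write $s=s_{j+1}$. Using the boundedness of $z$, then (5.3), and then Hölder's inequality, we obtain

$$\int_{B_{5/4}}s^{-d}\int_{Q(x,s)}|z(y)-z_j(x)|^2\,dy\,dx\le C\int_{B_{5/4}}(z_j-z_{j+1})^{p_0}\le CJ^{-p_0}.\tag{5.4}$$

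Let $T$ be a cell of the grid $\frac s2\mathbb Z^d$ that meets $B_1$, and let $z_T$ be the mean of $z$ over $T$. Then $T\subset B_{5/4}$, and $T\subset Q(x,s)$ for every interior point $x$ of $T$. For these $x$,

$$\int_T|z-z_T|^2\le\int_{Q(x,s)}|z(y)-z_j(x)|^2dy.$$

We average over $x\in T$ and sum over $T$. By (5.4), $\sum_T\int_T|z-z_T|^2\le CJ^{-p_0}$.

The index $j$ depends on $z$, but the grids are nested. Let $V_B$ be the space of piecewise constant functions for the finest grid $\frac{s_J}2\mathbb Z^d$. Then the distance from $z$ to $V_B$ is at most $CJ^{-p_0/2}$. The same holds for $(v-u)^+$. It remains to choose $J$ with $2CJ^{-p_0/2}\le\theta$. ∎

### 5.3. The complete coarse space

**Proposition 5.4.** Let Assumption 5.1 hold, and let $0<r<r'$ with $B_{r'}\subset D$. There is a subspace $V\subset L^2(B_r;\mathbb R^q)$ such that

$$\dim V\le C_dN\Big(\frac{r'}{r'-r}\Big)^{d-1},\qquad\min_{\psi\in V}\|u-v-\psi\|_{B_r}\le\tfrac14\|u-v\|_{B_{r'}}\quad(u,v\in\mathcal S).$$

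*Proof.* Let $\rho(x)=(r'-\operatorname{dist}(x,o))/8$. By Vitali's covering lemma, there are points $x_i\in B_r$ such that, with $\rho_i=\rho(x_i)$, the balls $U_i=B(x_i,\rho_i)$ cover $B_r$ and the balls $\frac15U_i$ are disjoint. Note that $2U_i\subset B_{r'}$.

*Overlap.* Suppose that $y\in2U_i$. Since $\rho$ is $\frac18$-Lipschitz, $\frac34\rho_i\le\rho(y)\le\frac54\rho_i$. Therefore

$$\tfrac15U_i\subset B(y,3\rho(y))\subset6U_i.$$

By (2.1), $|\frac15U_i|\ge30^{-d}|B(y,3\rho(y))|$. Hence $y$ lies in at most $30^d$ of the balls $2U_i$.

*Number of balls.* Consider the indices with $s<\rho_i\le2s$. The corresponding balls $\frac15U_i$ lie in $B_{r'}\setminus B_{r'-17s}$, where a ball of nonpositive radius is empty. By (2.1), this set has volume at most $17d\,(s/r')|B_{r'}|$. Since $B_{r'}\subset B(x_i,2r')$, each of these balls has volume at least $(s/(10r'))^d|B_{r'}|$. There are thus at most $C_d(r'/s)^{d-1}$ such indices.

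All radii exceed $(r'-r)/8$. We sum over $s=2^l(r'-r)/8$, $l\ge0$. Since $d\ge2$, there are at most $C_d(r'/(r'-r))^{d-1}$ balls in total.

*Approximation.* Partition $B_r$ into measurable sets $E_i\subset U_i$, and let $V=\bigoplus_i\mathbb 1_{E_i}V_{U_i}$. For $w=u-v$,

$$\min_{\psi\in V}\|w-\psi\|_{B_r}^2\le\theta^2\sum_i\|w\|_{2U_i}^2\le30^d\theta^2\|w\|_{B_{r'}}^2=\tfrac1{16}\|w\|_{B_{r'}}^2.\qquad∎$$

## 6. Bound of the dimension

In this section, $\mathcal S$ satisfies Assumption 5.1. By Propositions 5.2 and 5.3, all results apply to the problems (A) and (B). For $Y\subset\mathcal S$, we write $\operatorname{diam}_rY=\sup_{u,v\in Y}\|u-v\|_{B_r}$.

### 6.1. Bound of the covering numbers

**Lemma 6.1 (One layer).** Let $r,r',V$ be as in Proposition 5.4. Every $Y\subset\mathcal S$ with $\operatorname{diam}_{r'}Y\le\varepsilon$ is a union of at most $17^{\dim V}$ sets $Y'$ with $\operatorname{diam}_rY'\le\varepsilon/2$.

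*Proof.* Let $P$ be the orthogonal projection of $L^2(B_r;\mathbb R^q)$ onto $V$. The set $PY$ lies in a ball of radius $\varepsilon$ in $V$. By comparing volumes, this ball is covered by at most $17^{\dim V}$ balls of radius $\varepsilon/8$. If $Pu$ and $Pv$ lie in the same small ball, then

$$\|u-v\|_{B_r}\le\|P(u-v)\|_{B_r}+\|(I-P)(u-v)\|_{B_r}\le\frac\varepsilon4+\frac\varepsilon4.\qquad∎$$

**Corollary 6.2 (Entropy).** There is $C_1=C_1(d)\ge1$ with the following property. Let $B_{2R}\subset D$, and let $m\ge1$ be an integer. Every $Y\subset\mathcal S$ with $\operatorname{diam}_{2R}Y\le\varepsilon$ is a union of at most $\exp(C_1Nm^d)$ sets $Y'$ with $\operatorname{diam}_RY'\le2^{-m}\varepsilon$.

*Proof.* Let $r_l=(2-l/m)R$ for $0\le l\le m$. In step $l=1,\dots,m$, apply Lemma 6.1 with $r'=r_{l-1}$ and $r=r_l$ to each set from the previous step. Each step halves the bound for the diameter. It multiplies the number of sets by at most $\exp(C_dNm^{d-1})$. ∎

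### 6.2. Bound for local solutions

By Corollary 6.2, about $m^d$ bits describe a solution to accuracy $2^{-m}$. We now show that they can be stored in about $m^{d-1}$ linear measurements.

**Theorem 6.3.** Let $0<\beta<1$. There are $C,c>0$, depending only on $d,N,\beta$, with the following property. Let $B_{2R}\subset D$, let $Y\subset\mathcal S$ satisfy $\operatorname{diam}_{2R}Y\le1$, and let $n\ge1$. Then there is a bounded linear map $L:L^2(B_R;\mathbb R^q)\to\mathbb R^n$ such that, for all $u,v\in Y$,

$$|Lu-Lv|\le C\|u-v\|_{B_R}^\beta,\tag{6.1}$$

$$\|u-v\|_{B_R}\le C\Big(|Lu-Lv|^\beta+\exp\big(-cn^{1/(d-1)}\big)\Big).\tag{6.2}$$

*Proof.* All norms are those of $L^2(B_R)$. Put $A=C_1N$ and $\tau=(1-\beta)/2$. By Corollary 6.2, for each $j\ge1$ there are a set $Y_j\subset Y$ and a map $\pi_j:Y\to Y_j$ with

$$\#Y_j\le e^{Aj^d},\qquad\|u-\pi_ju\|\le2^{-j}.$$

Let $Z_j$ be the set of differences of elements of $Y_j\cup Y_{j+1}$. Then $\#Z_j\le e^{A'j^d}$ with $A'=2^{d+2}A$.

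*Choice of $L$.* Let $J\ge0$ be the largest integer with

$$3AJ^{d-1}\le\tau n\log2.$$

Let $P$ be the orthogonal projection onto the finite-dimensional space $W=\operatorname{span}(Y_1\cup\dots\cup Y_J)$. We take $L=n^{-1/2}GP$, where $G:W\to\mathbb R^n$ has independent standard Gaussian entries in an orthonormal basis of $W$.

For fixed $z$, the random variable $n|Lz|^2$ is distributed as $\|Pz\|^2\chi_n^2$. The standard tail bounds for $\chi_n^2$ give, for $s>0$,

$$\mathbb P\big(|Lz|>(1+s)\|z\|\big)\le e^{-s^2/2}\quad\text{for all }z,$$

$$\mathbb P\big(|Lz|<s\|z\|\big)\le(\sqrt e\,s)^n\quad\text{for }z\in W.$$

We apply the first bound to all $z\in Z_j$, $j\ge1$, with $s^2=2(A'j^d+2j)$. The total probability of failure is at most $\sum_je^{-2j}<1/4$.

We apply the second bound to all $z\in Y_j-Y_j$, $1\le j\le J$, with $s=e^{-3/2}2^{-\tau j}$. By the choice of $J$, the total probability of failure is at most

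$$\sum_{j=1}^Je^{2Aj^d}e^{-n}2^{-\tau jn}\le\sum_{j\ge1}e^{-1-j}<\frac14.$$

We can thus fix $L$ such that

$$|Lz|\le Cj^{d/2}\|z\|\qquad(z\in Z_j,\ j\ge1),\tag{6.3}$$

$$\|z\|\le e^{3/2}2^{\tau j}|Lz|\qquad(z\in Y_j-Y_j,\ 1\le j\le J).\tag{6.4}$$

*Proof of (6.1).* We have $u-\pi_ju=\sum_{i\ge j}(\pi_{i+1}u-\pi_iu)$. The $i$-th term lies in $Z_i$ and has norm at most $2^{1-i}$. Since $L$ is bounded, (6.3) gives

$$|L(u-\pi_ju)|\le Cj^{d/2}2^{-j}.\tag{6.5}$$

If $\|u-v\|>0$, choose $j\ge1$ with $2^{-j}<\|u-v\|\le2^{1-j}$. Then $\pi_ju-\pi_jv$ lies in $Z_j$ and has norm at most $2^{2-j}$. By (6.3) and (6.5),

$$|L(u-v)|\le Cj^{d/2}2^{-j}\le C\|u-v\|^\beta.$$

*Proof of (6.2).* Let $\ell=|L(u-v)|$. We may assume that $\ell\le1$. For $1\le j\le J$, (6.4) and (6.5) give

$$\|u-v\|\le2^{1-j}+e^{3/2}2^{\tau j}\big(\ell+Cj^{d/2}2^{-j}\big)\le C\big(2^{\tau j}\ell+2^{-\beta j}\big).$$

The resulting bound also holds for $j=0$, since $\|u-v\|\le1$. Take the largest $j\in\{0,\dots,J\}$ with $2^j\ell\le1$. Then

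$$2^{\tau j}\ell\le\ell^{1-\tau}\le\ell^\beta,\qquad2^{-\beta j}\le(2\ell)^\beta+2^{-\beta J}.$$

Since $J\ge cn^{1/(d-1)}-1$, this proves (6.2). ∎

Thus any $v\in Y$ that nearly reproduces the $n$ measurements of $u$ is close to $u$. On $B_{R/2}$, the estimate carries over to the energy norm for type (A) by (5.1), and to the maximum norm for type (B) by (5.2). We make no claim about the cost of finding $v$.

### 6.3. Complete bound for entire solutions

**Theorem 6.4.** Let $D=M$ and $k\ge1$. There is $C_2=C_2(d)$ such that

$$\overline{\dim}\,\mathcal S_k^t\le C_2Nk^{d-1}\qquad\text{in }H,\text{ for every }t>0.\tag{6.6}$$

Moreover, for every integer $n>2C_2Nk^{d-1}$, there is a bounded linear map $L:H\to\mathbb R^n$ that is injective on all of $\mathcal S_k$. It maps each $\mathcal S_k^t$ homeomorphically onto its image.

*Proof.* *Box dimension.* Put $\gamma=k+d/2$, $m=\lceil3\gamma\rceil$, and $t'=2t|B_1|^{1/2}$. By (2.1),

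$$\operatorname{diam}_R\mathcal S_k^t\le t'R^\gamma\qquad(R\ge1).$$

Fix $j\ge1$. We start at the radius $4^j$ and apply Corollary 6.2 $j$ times, ending at the radius $2^j$. This writes $\mathcal S_k^t$ as a union of at most $\exp(C_1Nm^dj)$ sets $Y'$ with

$$\operatorname{diam}_{2^j}Y'\le2^{-mj}\,t'\,4^{\gamma j}\le t'\,2^{-\gamma j}.$$

For any $u,v\in\mathcal S_k^t$, the rest of $M$ contributes

$$\int_{M\setminus B_{2^j}}|u-v|^2e^{-\operatorname{dist}(x,o)}dx\le t'^2\sum_{i\ge j}e^{-2^i}2^{2\gamma(i+1)}\le C_\gamma\,t'^2\,2^{-2\gamma j}.$$

Each $Y'$ therefore has diameter at most $(1+C_\gamma)^{1/2}t'2^{-\gamma j}$ in $H$. Letting $j\to\infty$ gives

$$\overline{\dim}\,\mathcal S_k^t\le\frac{C_1Nm^d}{\gamma\log2}\le C_2Nk^{d-1}.$$

*Embedding.* We use the argument of [19, 25]. Let $(e_l)_{l\ge1}$ be an orthonormal basis of $H$, and let $\xi_{il}$ be independent standard Gaussian variables. Define

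$$(Lz)_i=\sum_l2^{-l}\xi_{il}\langle z,e_l\rangle_H,\qquad1\le i\le n.$$

Almost surely, $L$ is bounded. For fixed $z$, the components of $Lz$ are independent Gaussians with variance $\sigma(z)^2=\sum_l4^{-l}\langle z,e_l\rangle_H^2$. The function $\sigma$ is continuous, and it is positive for $z\ne0$.

Fix an integer $t\ge1$, and let $X_t$ be the closure of $\mathcal S_k^t$ in $H$. It is compact by (6.6). The set

$$Z=\{u-v:\ u,v\in X_t,\ \|u-v\|_H\ge1/t\}$$

is compact as well, so $\sigma\ge\sigma_0>0$ on $Z$. Choose $s$ with $2C_2Nk^{d-1}<s<n$. By (6.6), for all small $\varepsilon$ the set $Z$ contains an $\varepsilon$-net with at most $\varepsilon^{-s}$ points.

Suppose that $\|L\|\le T$ and that $L$ vanishes at a point of $Z$. Then $|Lz|\le T\varepsilon$ for some point $z$ of the net. This event has probability at most $\varepsilon^{-s}(T\varepsilon/\sigma_0)^n$, which tends to zero with $\varepsilon$.

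We take the union over all integers $t$ and $T$. It follows that $L$ is almost surely injective on $\bigcup_tX_t$. Finally, a continuous injection on the compact set $X_t$ is a homeomorphism onto its image. ∎

## 7. Examples and optimality

### 7.1. Obstacle problems

For obstacle problems, no growth condition is needed.

**Corollary 7.1.** Let $0\le f\in L^\infty(\mathbb R^d)$. Let $a$, with $q=1$, and $F$ be as in Section 2, with $a(x,0)=0$ and $F(0,x)=0$. Consider the set of all nonnegative solutions in $\mathbb R^d$ of one of the equations

$$\operatorname{div}a(x,\nabla u)=f\,\mathbb 1_{\{u>0\}},\qquad F(D^2u,x)=f\,\mathbb 1_{\{u>0\}}.$$

This set is mapped injectively into $\mathbb R^n$ by $n=n(d,\lambda,\Lambda)$ bounded linear functionals on $H$.

*Proof.* The function $b(x,s)=f(x)\mathbb 1_{\{s>0\}}$ is nondecreasing in $s$, so the equations are of type (A) and (B).

Each solution also solves a linear uniformly elliptic equation with measurable coefficients and right-hand side bounded by $\|f\|_\infty$. In the first case, with $\xi=\nabla u$ and $a=a(x,\xi)$, the matrix is

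$$|\xi|^{-2}\big((a\cdot\xi)I+a\otimes\xi-\xi\otimes a\big),$$

and it is $\lambda I$ where $\xi=0$. In the second case, we use $-\mathcal M^+(-X)\le F(X,x)\le\mathcal M^+(X)$.

The Harnack inequalities [17, Theorems 8.17, 8.18, 9.20, 9.22] now give

$$\sup_{B_R}u\le C\big(u(0)+R^2\|f\|_\infty\big).$$

Hence $u\in\mathcal S_2$, and Theorem 6.4 applies. ∎

### 7.2. The exponents cannot be improved

Consider the Laplace equation in $\mathbb R^d$. The harmonic polynomials of degree at most $m$ form a space of dimension $h_m\ge m^{d-1}/(d-1)!$. This shows that the order in Theorem 6.4 is optimal.

Homogeneous harmonic polynomials of different degrees are orthogonal on balls centered at the origin. Each $u$ in this space therefore satisfies $\|u\|_{B_2}\le2^{m+d/2}\|u\|_{B_1}$. Let $Y$ consist of the harmonic functions with $\|u\|_{B_2}\le1/2$. Viewed in $L^2(B_1)$, the set $Y$ contains a ball of dimension $h_m$ and radius $r_m=2^{-m-d/2-1}$.

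Covering this ball by sets of diameter $r_m^2$ requires at least $r_m^{-h_m}\ge e^{cm^d}$ sets. So the exponent $d$ in Corollary 6.2 is optimal.

If $n<h_m$, then by the Borsuk–Ulam theorem every continuous map $Y\to\mathbb R^n$ identifies two points at distance $2r_m$; cf. [15]. So the exponent $1/(d-1)$ in (6.2) is optimal, even among nonlinear continuous measurements.

### 7.3. A matching lower bound for planar equations

In the plane, the order in Theorem 6.4 is attained by every scalar equation of the following form. We use standard facts on quasiconformal maps from [3]; for families of homeomorphic solutions, see [2].

**Proposition 7.2.** Consider $\operatorname{div}a(x,\nabla u)=0$ in $\mathbb R^2$, with $q=1$ and $a(x,0)=0$. There is $K=K(\lambda,\Lambda)$ such that $\overline{\dim}\,\mathcal S_k^t\ge2\lfloor k/K\rfloor$ for every $k\ge1$ and all sufficiently large $t$.

*Proof.* *Complex form.* Identify $\mathbb R^2$ with $\mathbb C$. By strong monotonicity, $\xi\mapsto\xi+a(z,\xi)$ is a bijection. We may thus define $\mathcal H$ by

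$$\mathcal H\Big(z,\tfrac12\overline{(\xi+a(z,\xi))}\Big)=\tfrac12\big(\xi-a(z,\xi)\big).$$

Then $\mathcal H(z,0)=0$, and $\mathcal H(z,\cdot)$ is Lipschitz with constant $\kappa=(1-4\lambda/(1+\Lambda)^2)^{1/2}<1$. If $f=u+iv$ solves $f_{\bar z}=\mathcal H(z,f_z)$, then $a(z,\nabla u)=-i\nabla v$, so $u$ solves our equation. Put $K=(1+\kappa)/(1-\kappa)$ and $m=\lfloor k/K\rfloor$. We may assume that $m\ge1$.

*Truncated problem.* Let $\mathcal C$ and $\mathcal B$ be the Cauchy and Beurling transforms, and choose $p>2$ with $\kappa\|\mathcal B\|_{L^p\to L^p}<1$. Fix $R>0$. For a complex polynomial $P$ of degree at most $m$, the equation

$$h=\mathbb 1_{B_R}\,\mathcal H(z,P'+\mathcal Bh)$$

has a unique solution in $L^p$ by the contraction principle, and $h$ depends continuously on $P$. Set $f_P=P+\mathcal Ch$. This function solves the complex equation in $B_R$ and is holomorphic outside $\overline{B_R}$. It equals $P+O(1/z)$ at infinity, and $f_0=0$.

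A difference $g=f_P-f_{\tilde P}$ satisfies $|g_{\bar z}|\le\kappa\mathbb 1_{B_R}|g_z|$. By the Stoilow factorization, $g=Q\circ\phi$. Here $Q$ is entire, and $\phi$ is a $K$-quasiconformal map of $\mathbb C$ that fixes $0$ and $1$ and is conformal near infinity. Since $g=O(|z|^m)$, the function $Q$ is a polynomial of degree at most $m$.

The $K$-quasiconformal maps fixing $0$ and $1$ form a compact family, and they satisfy $|\phi(z)|\le C_K(1+|z|)^K$. Lagrange interpolation at $\phi(0),\dots,\phi(m)$ therefore gives

$$|g(z)|\le C_{K,m}(1+|z|)^{Km}\max_{0\le j\le m}|g(j)|.\tag{7.1}$$

Consider the continuous map $P\mapsto(f_P(0),\dots,f_P(m))$ from $\mathbb C^{m+1}$ to itself. It is injective by (7.1). It is proper by (7.1) with $\tilde P=0$, because the coefficients of $P$ are Laurent coefficients of $f_P$ on $|z|=2R$. By invariance of domain, it is onto.

*Passage to the limit.* For $\zeta$ in the unit ball of $\mathbb C^m$, choose $P$ with $f_P(0)=0$ and $f_P(j)=\zeta_j$ for $1\le j\le m$. In the factorization $f_P=Q\circ\phi$, the coefficients of $Q$ are bounded independently of $R$. Along a sequence $R\to\infty$, these functions thus converge locally uniformly to some $f^\zeta=u^\zeta+iv^\zeta$. By (5.1), their real parts converge in $H^1_{\rm loc}$. Hence $a(z,\nabla u^\zeta)=-i\nabla v^\zeta$, and (7.1) shows that $u^\zeta\in\mathcal S_k^t$ with $t$ independent of $\zeta$.

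The difference $g=f^\zeta-f^{\zeta'}$ is $K$-quasiregular and vanishes at $0$. Morrey's estimate [17, Section 12.1] bounds its oscillation on a disc by its Dirichlet norm on the doubled disc. We also have $|\nabla g|\le C|\nabla(u^\zeta-u^{\zeta'})|$. With (5.1), we obtain

$$|\zeta-\zeta'|\le C\|\nabla g\|_{B_{2m+2}}\le C\|u^\zeta-u^{\zeta'}\|_H.$$

The unit ball of $\mathbb C^m$ is therefore a Lipschitz image of a subset of $\mathcal S_k^t$. ∎

### 7.4. The role of monotonicity

For systems, strong monotonicity cannot be weakened to strong quasiconvexity. Müller and Šverák [27] constructed a smooth, strongly quasiconvex integrand whose Euler–Lagrange system has nonzero, compactly supported Lipschitz solutions in the plane. Sums of translates of one such solution with disjoint supports are again solutions, and they are uniformly bounded. Moving the translates independently gives continuous injective families with arbitrarily many parameters, so the conclusion of Theorem 6.4 fails.
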